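\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\hh}{\mathfrak h}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\bE}{\mathbf E}
\newcommand{\tE}{\widetilde{\mathbf E}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Lyapunov and Lieb--Thirring inequalities]
{Optimal Lyapunov inequalities at higher eigenvalues and the Lieb--Thirring conjecture in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $L_p$ Lyapunov-type inequality for $\Delta u+a(x)u=\nu u$ which involves all the positive eigenvalues $\nu$ at once, that is, the Lieb--Thirring inequality. For every sufficiently large dimension $N$, every domain and every $p\geq N/2+1$, we prove that the optimal constant is the semiclassical one and that it is not attained. This range of $p$ cannot be enlarged. The endpoint $p=N/2+1$ is the 1976 conjecture of Lieb and Thirring that Thomas--Fermi theory bounds the kinetic energy of fermions from below. We obtain it, in these dimensions, with an additional positive gradient term.
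\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^N$ be a bounded domain. We are concerned with the linear problem
\begin{equation}\label{prob}
\Delta u(x)+a(x)u(x)=\nu u(x),\ x\in\Omega,\qquad u(x)=0,\ x\in\partial\Omega .
\end{equation}
A Lyapunov inequality says that the coefficient $a$ must be large if this problem has nontrivial solutions. In the classical one, $\Omega=(0,L)$, $\nu=0$, and the conclusion is $\int_0^La^+>4/L$.

A larger coefficient should be needed when zero is a higher eigenvalue. For ordinary equations with Neumann conditions, Ca\~nada and Villegas \cite{CV1} computed the optimal $L_1$ constant at every eigenvalue. For partial differential equations, the first eigenvalue was treated in \cite{CMV} and the radial higher eigenvalues of a ball in \cite{CV2}. These two papers show that, for $N\geq3$, the optimal $L_p$ constant is positive exactly when $p\geq N/2$. They leave its value undetermined for finite $p\geq N/2$.

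Our aim is an explicit optimal constant which covers all the higher eigenvalues, with no symmetry assumption on $a$ or $\Omega$. We do not use the constants of \cite{CV2}, which are attached to one eigenvalue of one domain. Instead, let $N\geq3$, $N/2\leq p<\infty$, and let $\nu_1\geq\dots\geq\nu_k>0$ be the positive eigenvalues of (\ref{prob}), repeated according to multiplicity. We set
\begin{equation}\label{beta}
\beta_p=\inf\left\{\frac{\int_\Omega(a^+)^p}{\sum_{j=1}^k\nu_j^{\,p-N/2}}:\ a\in L^p(\Omega),\ k\geq1\right\}.
\end{equation}
The sum has at least $l$ terms if $a$ lies strictly above the $l$-th eigenvalue of $-\Delta$, and for $p=N/2$ it just counts them. By scaling, $\beta_p$ does not depend on $\Omega$, and $1/\beta_p$ is the best constant in the Lieb--Thirring inequality \cite{LT} (the Cwikel--Lieb--Rozenblum inequality if $p=N/2$). Weyl's law gives
\begin{equation}\label{betacl}
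\beta_p\leq\beta_p^{\rm cl}:=(4\pi)^{N/2}\,\frac{\Gamma(p+1)}{\Gamma(p+1-N/2)} .
\end{equation}

Laptev and Weidl \cite{LW} proved that $\beta_p=\beta_p^{\rm cl}$ for $p\geq N/2+3/2$. Helffer and Robert \cite{HR} proved that $\beta_p<\beta_p^{\rm cl}$ for $p<N/2+1$. Lieb and Thirring \cite{LT} conjectured that equality holds at $p=N/2+1$ for all $N\geq3$. This is the exponent which enters the proof of the stability of matter, and the conjecture is a central open problem of the subject (see the survey \cite{F}).

At this exponent, the bound $\beta_p^{\rm cl}/\beta_p\leq1.456$ was obtained in \cite{FHJN}. Recently Read and Schulz \cite{RS} found the sharp constant in dimension one, also for operator-valued coefficients (see \cite{O} for the other exponents in that dimension). By the method of \cite{LW}, their result gives $\beta_p^{\rm cl}/\beta_p\leq2/\sqrt3$ for every $N$. In another direction, Nam \cite{Nam} came arbitrarily close to the semiclassical constant at the price of a large gradient error. As far as we know, the conjecture has not been established in any dimension $N\geq3$.

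Here we prove it for all $N\geq N_0$. We have not computed $N_0$, and the value that the proof gives is certainly very large. The dimensions $3\leq N<N_0$, including the physical one, remain open.

As in \cite{LW}, we regard the Laplacian in some of the variables as part of an operator-valued coefficient. Passing to the semiclassical expression in a fixed number $m$ of variables costs a gradient term in those variables. Doing so in the remaining $N-m$ variables gains a gradient term. If the first $m$ directions are chosen at random and $N$ is large, the gain exceeds the cost.

Section 2 contains the statements and the operator-valued inequality on which they rest. In Section 3 we consider waves whose momenta all have a positive component in one direction. In Section 4 we assemble such pieces and obtain the operator-valued inequality. Section 5 returns to scalar coefficients and compares the gain with the cost.

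\section{Main results}

\begin{theorem}\label{main}
There is an integer $N_0$ such that the following statements hold for every $N\geq N_0$ and every bounded domain $\Omega\subset\R^N$.
\begin{enumerate}
\item $\beta_p=\beta_p^{\rm cl}\iff p\geq\frac N2+1$.
\item If $p\geq\frac N2+1$, then $\beta_p$ is not attained.
\end{enumerate}
\end{theorem}

The implication from left to right in (1) is the theorem of \cite{HR}. The rest will follow from an inequality for orthonormal functions. Put
$$L_{s,d}=\frac{\Gamma(s+1)}{(4\pi)^{d/2}\Gamma(s+1+d/2)},\quad L_d=L_{1,d},\quad c_d=L_{0,d},\quad K_d=\frac d{d+2}\,c_d^{-2/d}.$$
With these constants, Young's inequality reads
\begin{equation}\label{young}
K_d\rho^{1+2/d}-V\rho+L_dV^{1+d/2}\geq0\qquad(\rho,V\geq0),
\end{equation}
with equality if and only if $\rho=c_dV^{d/2}$.

\begin{theorem}\label{kinetic}
There are absolute constants $N_0$ and $c>0$ with the following property. If $N\geq N_0$, if $u_1,\dots,u_k\in H^1(\R^N)$ are orthonormal in $L^2(\R^N)$ and $\rho=\sum_j|u_j|^2$, then
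$$\sum_{j=1}^k\int_{\R^N}|\nabla u_j|^2\geq K_N\int_{\R^N}\rho^{1+2/N}+c\int_{\R^N}|\nabla\sqrt\rho|^2 .$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{kinetic} to the eigenfunctions of (\ref{prob}) with positive eigenvalue, extended by zero. By (\ref{young}),
$$\sum_j\nu_j=\int a\rho-\sum_j\int|\nabla u_j|^2<L_N\int(a^+)^{1+N/2}.$$
If $s=p-N/2>1$, we follow \cite{AL}: we apply this to $a-t$ and integrate against $t^{s-2}dt$ over $t>0$. The result is $\sum_j\nu_j^s<L_{s,N}\int(a^+)^p$. Since $L_{s,N}=1/\beta_p^{\rm cl}$, we conclude by (\ref{betacl}).
\end{proof}

The main tool for Theorem \ref{kinetic} is an inequality in a fixed dimension $m$, for functions with values in a separable Hilbert space $\hh$. We write $D=-i\nabla$ and $t_\pm=\max\{\pm t,0\}$. The traces on $\hh$ and on $L^2(\R^m;\hh)$ are $\tr$ and $\Tr$, and $\|\cdot\|_1$, $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms. The letters $\lambda,\kappa,\mu$ denote integer powers of $2$. Constants $C,c$ may depend on $m$, but never on $\hh$ or $N$.

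A \emph{state} is an operator $0\leq\gamma\leq1$ of finite rank on $L^2(\R^m;\hh)$ with range in $H^1$. Its density $\varrho_\gamma(x)=\gamma(x,x)$ is an operator on $\hh$. It belongs to the class
$$\cP=\Big\{\varrho:\ \varrho(x)\geq0,\ \int_{\R^m}\tr\varrho^{1+2/m}<\infty\Big\}.$$
To each $\varrho\in\cP$ we associate $r=(\varrho/c_m)^{1/m}$. Fix a smooth $\psi\geq0$, supported in $[1/2,2]$, with $\sum_\lambda\psi(t/\lambda)=1$ for $t>0$. Let $\phi(t)=\int_0^t2s\psi(s)\,ds$, so that
\begin{equation}\label{layers}
\sum_\lambda\lambda^2\phi(t/\lambda)=t^2 .
\end{equation}
We measure the distance between two densities, and the oscillation of one density, by
\begin{align*}
\cE(\varrho,\varrho')&=\int\tr\big(K_m\varrho^{1+2/m}-\varrho\,r'^2+L_mr'^{\,m+2}\big)\,dx,\\
\cJ(\varrho)&=\sum_\lambda\cJ_\lambda,\qquad
\cJ_\lambda=\lambda^{m+2}\sup_{|h|\leq1/\lambda}\int\big\|\phi(r(x+h)/\lambda)-\phi(r(x)/\lambda)\big\|_2^2\,dx .
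\end{align*}

\begin{proposition}\label{key}
There exist an integer $m\geq6$ and constants $\theta\in(0,1)$, $C>0$ such that, for every $\hh$, every state $\gamma$ and every $\varrho_0\in\cP$,
$$\Tr(D^2\gamma)\geq K_m\int\tr\varrho_\gamma^{1+2/m}-(1-\theta)\,\cE(\varrho_\gamma,\varrho_0)-C\cJ(\varrho_0).$$
\end{proposition}

We shall often use Klein's argument. If $A,A'$ have orthonormal eigenbases $(e_j)$, $(e'_k)$ with eigenvalues $a_j$, $a'_k$, then
$$\tr\sum_if_i(A)g_i(A')=\sum_{j,k}|\langle e_j,e_k'\rangle|^2\sum_if_i(a_j)g_i(a'_k).$$
Hence scalar inequalities between such expressions pass to traces. For instance, $\cE\geq0$ by (\ref{young}).

\begin{lemma}\label{elem}
Let $m\geq2$ and $\varrho,\varrho'\in\cP$.
\begin{enumerate}
\item[i)] $\cJ(\varrho)\leq2\cJ(\varrho')+C\min\{\cE(\varrho,\varrho'),\cE(\varrho',\varrho)\}$.
\item[ii)] If $\varrho=GG^*$, where $G$ is an $H^1$ function with values in the Hilbert--Schmidt operators from some Hilbert space to $\hh$, then $\cJ(\varrho)\leq C\int\|\nabla G\|_2^2$.
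\end{enumerate}
\end{lemma}

\begin{proof}
For $\alpha>0$ we have $\sum_\lambda\lambda^\alpha|\partial_t\phi(t/\lambda)|\leq C_\alpha t^{\alpha-1}$. Therefore
\begin{equation}\label{scalar}
\sum_\lambda\lambda^{2\alpha}\big(\phi(s/\lambda)-\phi(t/\lambda)\big)^2\leq C_\alpha(s^\alpha-t^\alpha)^2 .
\end{equation}
Take $\alpha=1+m/2$. By homogeneity, the right side is at most a constant times the left side of (\ref{young}) with $d=m$, $\rho=c_ms^m$, $V=t^2$. Klein's argument and the triangle inequality give i).

Now take $\alpha=m/2$. Then (\ref{scalar}) shows that $\varrho^{1/2}\mapsto(\lambda^{m/2}\phi(r/\lambda))_\lambda$ is Lipschitz for the Hilbert--Schmidt norms. So is $G\mapsto(GG^*)^{1/2}$, by the inequality $\||X|-|Y|\|_2\leq\sqrt2\|X-Y\|_2$ of \cite{AY}. Since $\cJ_\lambda\leq\lambda^m\int\|\nabla\phi(r/\lambda)\|_2^2$, we obtain ii).
\end{proof}

\section{The one-way case}

In this section we restrict the momentum $\xi$ to a bounded region where $\xi\cdot e\geq\delta$, for a unit vector $e$ and some $0<\delta\leq1/16$. Conjugation by $e^{ib\,e\cdot x}$ does not change the coefficient, and in that region it increases $|\xi|^2$. This is the positivity behind Mourre's method \cite{M}. Averaging in $b$ will remove the singularity of the function $t_-$ at no cost.

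We denote by $M$ any quantity of the form $C\delta^{-q}$, where \emph{the exponent $q$ does not depend on $m$}. This will allow us to choose $m$ afterwards.

The first lemma is abstract. The splitting into blocks in its proof follows \cite{FLLS}, and the bound for the diagonal blocks uses an idea of Rumin \cite{R}. For a family $X_b$ on an interval $I$ with $|I|\leq1$, we write $\|X\|_I=\sup_{b\in I}(\|X_b\|_2+\|\partial_bX_b\|_2)$.

\begin{lemma}\label{average}
Let $B$ be a bounded self-adjoint operator with an orthonormal eigenbasis and eigenvalues $B_j$. Assume that $\Pi_b=\one(B+b<0)$ has finite rank for $b\in I$. Let $0\leq\gamma_b\leq W_b\leq w$ be continuous families of operators, with $\gamma_b$ of finite rank and $w$ a number. Put
$$\varepsilon(b)=\Tr\big((B+b)\gamma_b\big)+\Tr\big((B+b)_-W_b\big),$$
and let $\gamma_b^0$ have the matrix elements $(W_b)_{jk}\one(B_j+B_k+2b<0)$. Then $\varepsilon\geq0$ and
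\begin{align}
\int_I\big|\Tr X_b(\gamma_b-\gamma_b^0)\big|\,db&\leq C\|X\|_I\Big(w\int_I\varepsilon\Big)^{1/2},\label{av1}\\
\int_I\big|\Tr X_b(\gamma_b^0-W_b\Pi_b)\big|\,db&\leq C\|X\|_I\,\|[B,W]\|_I .\label{av2}
\end{align}
\end{lemma}

\begin{proof}
Let $Q_b^+=\Pi_b^\perp\gamma_b\Pi_b^\perp$ and $Q_b^-=\Pi_b(W_b-\gamma_b)\Pi_b$. The diagonal blocks of $\gamma_b-\gamma_b^0$ are $Q_b^+$ and $-Q_b^-$. Moreover $0\leq Q_b^\pm\leq w$ and $\varepsilon(b)=\Tr|B+b|(Q_b^++Q_b^-)\geq0$.

For $s>0$ let $P_b=\one(|B+b|>s)$. Then $Q_b^\pm\leq2wP_b^\perp+2P_bQ_b^\pm P_b$ and $\int P_b^\perp db\leq2s$. Thus $Z^\pm=\int_IQ_b^\pm db$ satisfies
$$\Tr(Z^\pm-4ws)_+\leq2\int_I\Tr(P_bQ_b^\pm)\,db .$$
Integrating in $s$, we get $\|Z^\pm\|_2^2\leq16w\int_I\varepsilon$. We may assume that $X_b$ is self-adjoint. Then $\pm X_b\leq Y:=|X_{b_0}|+\int_I|\partial_bX_b|\,db$ and $\|Y\|_2\leq2\|X\|_I$. So the diagonal blocks contribute at most $\Tr Y(Z^++Z^-)$, which is bounded as required in (\ref{av1}).

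Now consider the pairs $(j,k)$ with $B_j+b<0\leq B_k+b$. If $B_k+b\geq|B_j+b|$, the element of $\gamma_b-\gamma_b^0$ is that of $\gamma_b$. Otherwise it is that of $\gamma_b-W_b$. Since $\gamma_b^2\leq w\gamma_b$ and $(W_b-\gamma_b)^2\leq w(W_b-\gamma_b)$, summing over these pairs gives
$$\sum(B_k-B_j)\,|(\gamma_b-\gamma_b^0)_{jk}|^2\leq2w\,\varepsilon(b).$$
A given pair occurs only for $b$ in an interval of length $B_k-B_j$. Also $\sum_{j,k}\sup_b|(X_b)_{jk}|^2\leq4\|X\|_I^2$. The Cauchy--Schwarz inequality completes the proof of (\ref{av1}).

Only these pairs and their transposes appear in $\gamma_b^0-W_b\Pi_b$. Hence the left side of (\ref{av2}) is at most $\sum_{j,k}|B_k-B_j|\sup_b|(W_b)_{jk}|\sup_b|(X_b)_{kj}|$, and we use Cauchy--Schwarz again.
\end{proof}

For the rest of the section $\dim\hh<\infty$, and $0<s_0\leq1/4$, $s_1>1$ are fixed numbers. Let $v$ be a smooth Hermitian matrix function on $\R^m$ with $s_0\leq v\leq s_1$ and $v=s_0$ outside a compact set. Put
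$$\omega^2=\sup_{|h|\leq1}\int\|v(x+h)-v(x)\|_2^2\,dx .$$
For arbitrary $h$, this integral is at most $(1+|h|)^2\omega^2$.

A \emph{symbol} is a smooth function $F(s,\xi)$ on $\R\times\R^m$ which equals a constant $F_\infty$ outside $\{|s|\leq s_1+2,\ |\xi|\leq200\}$. We write $|F|=\|F\|_{C^{10}}$ and
\begin{gather*}
(\Op F)u(x)=(2\pi)^{-m/2}\int e^{ix\cdot\xi}F(v(x),\xi)\,\hat u(\xi)\,d\xi,\\
\langle F\rangle=(2\pi)^{-m}\iint\tr F(v(x),\xi)\,dx\,d\xi .
\end{gather*}
For a trace class operator $R$, let $[R]$ be the least number such that
$$\|R\|_2\leq[R]\,\omega,\qquad|\Tr(R\Op G)|\leq[R]\,|G|\,\omega^2\quad\text{for all symbols }G .$$
A family of symbols $F_b$, which may depend on $\delta$, is \emph{moderate} if its derivatives of order $k$ in $(b,s,\xi)$ are bounded by $C_k\delta^{-q_k}$, with $q_k$ independent of $m$. A smooth family $R_b$ of trace class operators is \emph{negligible} if $[\partial_b^kR_b]$ has bounds of the same form.

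\begin{lemma}\label{calculus}
\begin{enumerate}
\item[i)] $\|\Op F\|\leq C|F|$. If $F(s_0,\cdot)=0$, then $\Op F$ is of trace class and its trace is $\langle F\rangle$.
\item[ii)] We have
\begin{gather*}
[\Op F\Op G-\Op(FG)]\leq C|F||G|,\qquad[(\Op F)^*-\Op\bar F]\leq C|F|,\\
[R\Op F]+[(\Op F)R]\leq C|F|[R].
\end{gather*}
\item[iii)] Let $Q$ be a real moderate symbol, independent of $b$, with $Q(s_0,\cdot)=1$, and let $B=\frac12(\Op Q+(\Op Q)^*)$. Let $F_b$ be moderate and $R_b$ negligible, both vanishing for $|b|\geq1/4$. If $f(t)=t_-$ or $f(t)=\one(t<0)$, then
$$\Big|\int\Tr\big((\Op F_b+R_b)f(B+b)\big)\,db-\int\langle F_bf(Q+b)\rangle\,db\Big|\leq M\omega^2 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Fourier transformation in $s$ gives $\Op F=F_\infty+\int e^{itv}F^t(D)\,dt$, where $\|F^t\|_{C^1}\leq C|F|(1+|t|)^{-9}$. If $F(s_0,\cdot)=0$, then $F_\infty=0$ and we may replace $e^{itv}$ by $e^{itv}-e^{its_0}\in C_c^\infty$. This proves i).

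For ii), let $g,g_1\in C_c^\infty$, and let $k,k_1$ be the convolution kernels of $g(D),g_1(D)$. The commutator $T=[g(D),e^{itv}]$ is of trace class, with trace zero and kernel $k(x-y)(e^{itv(y)}-e^{itv(x)})$. Therefore
\begin{equation}\label{comm}
\|T\|_2\leq C|t|\,\|g\|_{H^1}\,\omega .
\end{equation}
Let $P$ be a primitive of $s\mapsto ite^{i(t+t')s}$. Then
$$\big|(e^{its'}-e^{its})e^{it's'}-P(s')+P(s)\big|\leq|tt'|(s-s')^2 .$$
We apply Klein's argument to $v(x)$ and $v(x+h)$. The integral in $x$ of $\tr P(v(x+h))-\tr P(v(x))$ vanishes, so that
\begin{equation}\label{trcomm}
\begin{split}
|\Tr(Te^{it'v}g_1(D))|&\leq|tt'|\,\omega^2\int|k(-h)k_1(h)|(1+|h|)^2dh\\
&\leq C|tt'|\,\|g\|_{H^1}\|g_1\|_{H^1}\,\omega^2 .
\end{split}
\end{equation}
Now
$$\Op F\Op G-\Op(FG)=\iint e^{itv}\,[F^t(D),e^{it'v}]\,G^{t'}(D)\,dt\,dt' .$$
The Hilbert--Schmidt bound follows from (\ref{comm}). To estimate the trace against a third symbol, we move the commutator to the front by cyclicity. We then reorder the other factors as in (\ref{trcomm}). Each reordering produces a second commutator, and two commutators give $O(\omega^2)$ in trace norm by (\ref{comm}). This is the first estimate of ii). The second holds because $(\Op F)^*-\Op\bar F$ is an integral of commutators $T$. The third follows from the first.

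For iii), put $T_t=B\Op e^{itQ}-\Op(Qe^{itQ})$. Duhamel's formula reads
$$e^{itB}-\Op e^{itQ}=i\int_0^te^{i(t-t')B}\,T_{t'}\,dt' .$$
By ii), this bounds the Hilbert--Schmidt norm of the left side. Using that bound to replace $e^{i(t-t')B}$ by $\Op e^{i(t-t')Q}$, we obtain
$$[e^{itB}-\Op e^{itQ}]\leq M(1+|t|)^{30}.$$
Hence, if $g\in C_c^\infty(\R)$ and $g(1)=0$, parts i) and ii) give
\begin{equation}\label{smooth}
\big|\Tr\big((\Op F+R)g(B)\big)-\langle Fg(Q)\rangle\big|\leq M(|F|+[R])\,\omega^2\int|\hat g(t)|(1+|t|)^{30}dt .
\end{equation}
Take $\zeta_0\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ on $[-\frac14,\frac14]$. Write $F_b=\zeta_0(b)\int e^{i\tau b}\hat F_\tau\,d\tau$, and likewise for $R_b$. Integration in $b$ replaces $f$ by the smooth function
$$g_\tau(t)=\int\zeta_0(b)e^{i\tau b}f(t+b)\,db,$$
which vanishes for $t\geq1/2$. We cut it off outside an interval $[-M,M]$ containing the spectrum of $B$ and the range of $Q$. The last integral in (\ref{smooth}) is then at most $M(1+|\tau|)^{32}$. Since $|\hat F_\tau|+[\hat R_\tau]\leq M(1+|\tau|)^{-34}$, integrating (\ref{smooth}) in $\tau$ proves iii).
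\end{proof}

We now define the momentum cutoff. Let $\eta\geq0$ be smooth, positive exactly on $(1,128)$, with $\sum_\kappa\eta(t/\kappa)^2=1$ for $t>0$. Let $0\leq\vartheta\leq1$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. With $\hat\xi=\xi/|\xi|$, we set
\begin{equation}\label{chi}
\chi(\xi)=\eta(|\xi|)\,\vartheta(\hat\xi\cdot e/\delta),
\end{equation}
and we also write $\chi$ for $\chi(D)$. Choose coordinates $\xi=(\xi_1,\xi^\perp)$ with $\xi_1=\xi\cdot e$. For $|b|\leq\delta/16$ let $U_b=e^{ibx_1}$, so that $U_b^*\chi U_b$ is the multiplier $\chi_b(\xi)=\chi(\xi+be)$.

We claim that there is a symbol $Q$ as in Lemma \ref{calculus} iii), and a family $E_b>0$ with $E_b$ and $1/E_b$ moderate, such that
\begin{equation}\label{factor}
|\xi+be|^2-s=E_b^2\,(Q+b)\qquad\text{on }[s_0,s_1]\times\operatorname{supp}\chi_b .
\end{equation}
To see this, let $k$ be smooth and nondecreasing, with $k(t)=0$ for $t\leq0$ and $k(t)=\sqrt t$ for $t\geq1/9$. Let $0\leq\alpha\leq1$ be a symbol which vanishes for $s\leq1/4$ and equals $1$ for $1/2\leq s\leq s_1+1$, $|\xi|\leq129$. Define
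$$K=\delta\,k\big((s-|\xi^\perp|^2)/\delta^2\big),\qquad Q=\alpha\,(\xi_1-K)+1-\alpha .$$
Consider the quotient $(|\xi+be|^2-s)/(Q+b)$ in the region $\xi_1\geq3\delta/4$, $7/8\leq|\xi|\leq129$, $|s|\leq s_1+1$. Where $s>1/2$ and $s-|\xi^\perp|^2>\delta^2/9$, it equals $\xi_1+b+K$. At the other points both numerator and denominator are at least $c\delta^2$. So the quotient is smooth, is at least $c\delta^2$, and has moderate derivatives. The region contains a $c\delta$-neighbourhood of the set in (\ref{factor}). We obtain $E_b$ by taking the square root and joining it to the constant $1$ with a cutoff. This proves the claim.

Let $B$ be as in Lemma \ref{calculus} iii). Then $B-1$ is of trace class, so Lemma \ref{average} applies to $B$. Let $\bE_b=\Op E_b$ and $\tE_b=\Op(1/E_b)$. Since $\|\tE_b\bE_b-1\|_2\leq M\omega$, every Hilbert--Schmidt operator $X$ satisfies
\begin{equation}\label{invert}
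\|X-\bE_b^*(\tE_b^*X\tE_b)\bE_b\|_1\leq M\omega\|X\|_2 .
\end{equation}
Take $\zeta(b)=\delta^{-1/2}\zeta_1(b/\delta)$, where $\zeta_1\in C_c^\infty(-\frac1{16},\frac1{16})$ is real, $\int\zeta_1^2=1$, and $\zeta_1$ is a positive constant on $[-\frac1{32},\frac1{32}]$. For a state $\gamma$ we put
\begin{equation}\label{defR}
G_b=\zeta(b)\bE_bU_b^*\chi,\quad\gamma_b=G_b\gamma G_b^*,\quad W_b=G_bG_b^*,\quad\cR(\gamma)=\int\varepsilon(b)\,db\geq0,
\end{equation}
with $\varepsilon$ as in Lemma \ref{average}.

Finally, for an operator $X$ with kernel $\hat X(\xi,\xi')$ in Fourier variables, we write $\partial=\nabla_\xi+\nabla_{\xi'}$ and
$$\|X\|_{(\mu)}^2=\iint\big(\|\hat X\|_2^2+\mu^2\|\partial\hat X\|_2^2\big)\max\Big\{1,\frac{\mu^2}{|\xi-\xi'|^2}\Big\}\,d\xi\,d\xi' .$$
Note that $i\partial\hat X$ is the kernel of $[x,X]$, and that $\partial$ annihilates functions of $\xi-\xi'$.

\begin{lemma}\label{piece}
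For every state $\gamma$,
\begin{enumerate}
\item[i)] $\big|\Tr(\chi(D^2-v)\chi\gamma)+\langle\chi^2(s-|\xi|^2)_+\rangle-\cR(\gamma)\big|\leq\frac12\cR(\gamma)+M\omega^2$;
\item[ii)] $|\Tr(\chi X\chi\gamma)|\leq M\|X\|_{(1)}\,(\cR(\gamma)+\omega^2)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{factor}) and Lemma \ref{calculus} ii),
$$U_b^*\chi(D^2-v)\chi U_b=\chi_b\Op\big(E_b^2(Q+b)\big)\chi_b=\chi_b\big(\bE_b^*(B+b)\bE_b+R_b\big)\chi_b,$$
with $R_b$ negligible. The family $X_b=\tE_b^*R_b\tE_b$ is negligible too. We average with weight $\zeta^2$ and use (\ref{invert}):
$$\Tr(\chi(D^2-v)\chi\gamma)=\cR(\gamma)-\int\Tr\big(W_b(B+b)_-\big)db+\int\Tr(X_b\gamma_b)\,db+O(M\omega^2).$$
The family $W_b-\Op(\zeta^2E_b^2\chi_b^2)$ is negligible. By Lemma \ref{calculus} iii) and (\ref{factor}), the first integral is $\langle\chi^2(s-|\xi|^2)_+\rangle+O(M\omega^2)$. The families $[B,W_b]$ and $X_bW_b$ are also negligible. By Lemma \ref{average}, the second integral differs from $\int\Tr(X_bW_b\Pi_b)\,db$ by at most $M\omega\cR(\gamma)^{1/2}+M\omega^2$. This last integral is $O(M\omega^2)$ by Lemma \ref{calculus} iii). Part i) follows.

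Next let $\gamma,\gamma'$ be two states. The operator $\gamma_b^0$ is the same for both. So (\ref{invert}) and (\ref{av1}), applied with $X_b=\tE_b^*U_b^*YU_b\tE_b$, give
\begin{equation}\label{two}
|\Tr\chi Y\chi(\gamma'-\gamma)|\leq M\big(\|Y\|_2+\|[x_1,Y]\|_2\big)\big(\cR(\gamma)+\cR(\gamma')+\omega^2\big)^{1/2}.
\end{equation}
Write $A^h=e^{-ih\cdot D}Ae^{ih\cdot D}$ for the translate of an operator $A$, and let $|h|\leq1$. We have
$$\Tr\big(\chi(D^2-v)\chi(\gamma^h+\gamma^{-h}-2\gamma)\big)=\Tr\big(\chi(v^h-v)\chi(\gamma^h-\gamma)\big).$$
We estimate the left side by i). For the right side we use (\ref{two}) with $Y=\eta_0(D)(v^h-v)\eta_0(D)$, where $\eta_0\in C_c^\infty$ equals $1$ for $|\xi|\leq128$. Here $\|Y\|_2+\|[x_1,Y]\|_2\leq C\omega$. It follows that
$$\cR(\gamma^h)\leq M(\cR(\gamma)+\omega^2).$$

Let $d(k)$ be the mean of $|e^{ih\cdot k}-1|^2$ over $|h|\leq1$. It is comparable to $\min\{1,|k|^2\}$. Let $Y_h$ have the kernel $(e^{-ih\cdot k}-1)\hat X/d(k)$, where $k=\xi-\xi'$. Then $\Tr(\chi X\chi\gamma)$ is the mean of $\Tr\chi Y_h\chi(\gamma^h-\gamma)$. The mean of $\|Y_h\|_2^2+\|[x_1,Y_h]\|_2^2$ is at most $C\|X\|_{(1)}^2$. So ii) follows from (\ref{two}).
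\end{proof}

\section{The operator-valued case}

In this section we prove Proposition \ref{key}. We cover momentum space by dilates of the cutoffs (\ref{chi}). Two nearly opposite momenta can only be treated together with a small $\delta$, which costs a power of $\delta$. For large $m$, such pairs are rare enough to compensate. Some use of the dimension is necessary here, because for $m=1$ opposite momenta produce a logarithmic divergence (see \cite{FLLS}).

Until further notice $\dim\hh<\infty$, and $\varrho\in\cP$ is such that $r^2$ is smooth with compact support. Let
$$\Theta(t)=\sum_{\lambda<1/8}\lambda^2\phi(2)+\sum_{1/8\leq\lambda\leq256}\lambda^2\phi(t/\lambda),\qquad s_0=\Theta(0),\quad s_1=\max\Theta .$$
This function is nondecreasing, constant near $0$, and equal to $t^2$ on $[1/8,256]$. By (\ref{layers}),
\begin{equation}\label{Theta}
(\Theta(t)-|\xi|^2)_++\sum_{\lambda>256}\lambda^2\phi(t/\lambda)=(t^2-|\xi|^2)_+\qquad(t\geq0,\ 1\leq|\xi|\leq128).
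\end{equation}

Fix a state $\gamma$. For each $\kappa,\delta,e$ we make the unitary change of variables $x\mapsto\kappa x$ and apply Section 3 with $v(x)=\Theta(r(x/\kappa)/\kappa)$. We call the resulting quantities $\cR_\kappa$ and $\omega_\kappa$. In the original variables the cutoff is $\chi_\kappa=\chi(D/\kappa)$. Both $\chi_\kappa$ and $\cR_\kappa$ depend also on $(\delta,e)$. From the definition of $\Theta$,
\begin{equation}\label{omegas}
\sum_\kappa\kappa^2\omega_\kappa^2\leq C\cJ(\varrho).
\end{equation}

\begin{lemma}\label{far}
For fixed $\kappa,\delta,e$ and any operators $X_{\kappa'}$,
$$\sum_{\kappa'\geq128\kappa}|\Tr(\chi_\kappa X_{\kappa'}\chi_{\kappa'}\gamma)|\leq M\Big(\sum_{\kappa'}\|X_{\kappa'}\|_{(\kappa)}^2\Big)^{1/2}\Big(\sum_{\kappa'\geq\kappa}\frac{\kappa'}\kappa(\cR_{\kappa'}+\omega_{\kappa'}^2)\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
By scaling we take $\kappa=1$, and we absorb the absolute values into phases of the $X_{\kappa'}$. It suffices to treat finitely many $\kappa'=2^j$ with $j$ in one residue class modulo $7$. Let $\mathcal K$ consist of these and of $1$. The product of any two different $\chi_{\kappa'}$ with indices in $\mathcal K$ is zero.

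Let $I=[-\delta/32,\delta/32]$. For $\kappa'\in\mathcal K$, divide $I$ into $\kappa'$ equal intervals. On one of them, with centre $b_{\kappa'}$, the function $\varepsilon$ belonging to $\kappa'$ has integral at most $\cR_{\kappa'}/\kappa'$. We parametrize it by $b'=b_{\kappa'}+b/\kappa'$, $b\in I$.

We apply Lemma \ref{average} on the direct sum over $\mathcal K$, with all operators written in the original variables. The operator $B$ has the blocks $\kappa'(B^{(\kappa')}+b_{\kappa'})$, where $B^{(\kappa')}$ is the operator of Section 3 for $\kappa'$. Let $G_b$ be the column formed by the operators $G_{b'}$ of (\ref{defR}), and put $\gamma_b=G_b\gamma G_b^*$, $W_b=G_bG_b^*$. Then $W_b\leq M$ is block diagonal, and therefore so is $\gamma_b^0$. The blocks of $B+b$ are $\kappa'(B^{(\kappa')}+b')$, and $db=\kappa'db'$. Hence
$$\int_I\varepsilon\leq\sum_{\kappa'\in\mathcal K}\kappa'\cR_{\kappa'} .$$

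Let $X_b$ have the blocks
$$\tE_b^*\,e^{-ibx_1}X_{\kappa'}\,e^{i(b+\kappa'b_{\kappa'})x_1}\,\tE_{b'}$$
in the positions $(1,\kappa')$, $\kappa'\neq1$, and no others. The outer factors are those belonging to $1$ and $\kappa'$. Then $\Tr(X_b\gamma_b^0)=0$. Differentiating the exponentials produces $[x_1,X_{\kappa'}]$, so $\|X\|_I^2\leq M\sum\|X_{\kappa'}\|_{(1)}^2$. As in (\ref{invert}), for each $b\in I$,
$$\Big|\zeta(0)^{-2}\Tr(X_b\gamma_b)-\sum\Tr(\chi_1X_{\kappa'}\chi_{\kappa'}\gamma)\Big|\leq M\Big(\sum\|X_{\kappa'}\|_2^2\Big)^{1/2}\Big(\sum_{\mathcal K}\omega_{\kappa'}^2\Big)^{1/2}.$$
We average over $I$ and conclude by (\ref{av1}).
\end{proof}

We can now choose the dimension. Let $q\geq2$ be an integer such that Lemmas \ref{piece} and \ref{far} hold with $M=C\delta^{-q}$ for every $m$. For the rest of the paper,
$$\ell=2q+1,\qquad m=4\ell+6 .$$

\begin{lemma}\label{weak}
For every $\hh$, every state $\gamma$ and every $\varrho\in\cP$,
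\begin{equation}\label{weakeq}
\Tr\big((D^2-r^2)\gamma\big)\geq-L_m\int\tr r^{m+2}-C\cJ(\varrho).
\end{equation}
\end{lemma}

\begin{proof}
We approximate $r^2$, in the norm $(\int\tr|\cdot|^{1+m/2})^{2/(m+2)}$, by smooth functions $r_n^2\geq0$ with compact support, each acting on a fixed finite-dimensional subspace of $\hh$. Then $\cE(\varrho,\varrho_n)\to0$, so $\limsup\cJ(\varrho_n)\leq2\cJ(\varrho)$ by Lemma \ref{elem}. Compressing $\gamma$ to such a subspace does not increase $\Tr(D^2\gamma)$. So we may work under the standing assumptions of this section.

\emph{The decomposition.} Let $\pi$ be the measure on the pairs $(\delta,e)$, with $\delta\in\{2^{-4},2^{-5},\dots\}$ and $|e|=1$, given by $c\,\delta^\ell de$. We choose $c$ so that $\int\vartheta(\hat\xi\cdot e/\delta)^2d\pi=1$. Then $\sum_\kappa\int\chi_\kappa^2\,d\pi=1$ and $\int\delta^{-2q}d\pi<\infty$. Put
\begin{gather*}
v_\lambda=\lambda^2\phi(r/\lambda),\qquad z_\lambda=\Big(\sum_{\kappa>8\lambda}\eta(|D|/\kappa)^2\Big)^{1/2},\\
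X_\lambda=v_\lambda-z_\lambda v_\lambda z_\lambda-\sum_{\kappa\leq8\lambda}\int\chi_\kappa v_\lambda\chi_\kappa\,d\pi,\qquad X=\sum_\lambda X_\lambda .
\end{gather*}
The last sum converges in norm. Since $r^2=\sum v_\lambda$ and $z_\lambda v_\lambda z_\lambda\leq\lambda^2\phi(2)z_\lambda^2$,
$$D^2-r^2\geq\sum_\kappa\int\chi_\kappa\Big(D^2-\kappa^2\Theta(r/\kappa)-\sum_{\lambda>256\kappa}v_\lambda\Big)\chi_\kappa\,d\pi-X .$$
We take the trace against $\gamma$. We use Lemma \ref{piece} i), and also
$$\Tr(\chi_\kappa v_\lambda\chi_\kappa\gamma)\leq\Tr(\chi_\kappa v_\lambda\chi_\kappa)=(2\pi)^{-m}\int\chi_\kappa^2\,d\xi\int\tr v_\lambda\,dx .$$
By (\ref{Theta}), the phase space integrals add up to $L_m\int\tr r^{m+2}$. In view of (\ref{omegas}), we arrive at
\begin{equation}\label{almost}
\Tr\big((D^2-r^2)\gamma\big)\geq-L_m\int\tr r^{m+2}+\frac12\sum_\kappa\kappa^2\!\int\cR_\kappa\,d\pi-C\cJ(\varrho)-\Tr(X\gamma).
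\end{equation}

\emph{The kernel of $X$.} Let $f_\lambda(\xi)$ be the vector with components $z_\lambda(\xi)$ and $\chi_\kappa(\xi)$, $\kappa\leq8\lambda$, the latter regarded as elements of $L^2(\pi)$. It has norm one. Its first and second derivatives are bounded by $C/|\xi|$ and $C/|\xi|^2$, because $\int\delta^{-4}d\pi<\infty$. The kernel of $X_\lambda$ is
$$(2\pi)^{-m/2}\,\hat v_\lambda(\xi-\xi')\,n_\lambda(\xi,\xi'),\qquad n_\lambda=\tfrac12|f_\lambda(\xi)-f_\lambda(\xi')|^2 .$$
Consider the region $\mu/2\leq|\xi|\leq2\mu$, $|\xi'|\geq\mu/2$, and write $k=\xi-\xi'$. There $n_\lambda=0$ for $\lambda\leq2^{-11}\mu$, and for all $\lambda$
\begin{equation}\label{nl}
n_\lambda+\mu|\partial n_\lambda|\leq C\min\{1,|k|^2/\mu^2\}.
\end{equation}

Next let
$$g(\xi,\xi')=\int\vartheta(\hat\xi\cdot e/\delta)\,\vartheta(\hat\xi'\cdot e/\delta)\,d\pi,\qquad y=|\hat\xi+\hat\xi'| .$$
Take $\delta\in(y/64,y/32]$. Both factors in the integral equal $1$ if $e\cdot(\hat\xi+\hat\xi')\geq y/2$ and $|e\cdot(\hat\xi-\hat\xi')|\leq\delta$. These $e$ form a set of measure at least $c\delta$. Hence $g\geq cy^{\ell+1}$. Also $\mu|\partial g|\leq C$ in our region. The identity
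$$k=(|\xi|+|\xi'|)\,\hat\xi-|\xi'|\,(\hat\xi+\hat\xi')$$
shows that $|\hat k-\hat\xi|\leq2y$. Since $m-1>4\ell+4$, for every fixed $k\neq0$ we obtain
\begin{equation}\label{opposite}
\int\big(g^{-2}+\mu^2|\partial(1/g)|^2\big)\,d\xi\leq C\int_{|\xi|\leq2\mu}|\hat k-\hat\xi|^{-4\ell-4}d\xi\leq C\mu^m ,
\end{equation}
where the first integral is over our region.

\emph{The bound for $\Tr(X\gamma)$.} Let $\psi_\mu=\psi(|D|/\mu)$. As $X$ is self-adjoint, it suffices to estimate $\Tr(\psi_\mu X\psi_{\mu'}\gamma)$ for $\mu'\geq\mu$. If $\mu'\leq8\mu$ we put $\kappa=\kappa'=\mu/4$. If $\mu'\geq16\mu$ we put $\kappa=\mu/32$ and $\kappa'=\mu'/4\geq128\kappa$. In both cases
$$\psi_\mu X\psi_{\mu'}=\int\chi_\kappa Z_{\mu\mu'}\chi_{\kappa'}\,d\pi,\qquad
\hat Z_{\mu\mu'}=\frac{\psi(|\xi|/\mu)\,\psi(|\xi'|/\mu')}{\eta(|\xi|/\kappa)\,\eta(|\xi'|/\kappa')}\,\frac{\hat X}{g}.$$
The arguments of $\eta$ stay in $[2,64]$ on the support of the numerator. For $\lambda>2^{-11}\mu$, Plancherel's theorem gives
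$$\int\|\hat v_\lambda(k)\|_2^2\min\{1,|k|^2/\mu^2\}\,dk\leq C(\lambda/\mu)^2\lambda^{2-m}\cJ_\lambda .$$
Together with (\ref{nl}) and (\ref{opposite}), this yields
$$\Big(\sum_{\mu'\geq\mu}\|Z_{\mu\mu'}\|_{(\mu)}^2\Big)^{1/2}\leq C\mu\Lambda_\mu,\qquad
\Lambda_\mu:=\sum_{\lambda>2^{-11}\mu}(\mu/\lambda)^{m/2-2}\cJ_\lambda^{1/2}.$$
Since $m>4$, we have $\sum\Lambda_\mu^2\leq C\cJ(\varrho)$. We use Lemma \ref{piece} ii) for $\mu'\leq8\mu$ and Lemma \ref{far} for the other terms:
\begin{align*}
|\Tr(X\gamma)|&\leq C\int\delta^{-q}\sum_\mu\Lambda_\mu\Big(\sum_{\kappa\geq\mu/32}\frac\mu\kappa\,\kappa^2(\cR_\kappa+\omega_\kappa^2)\Big)^{1/2}d\pi\\
&\leq\frac12\sum_\kappa\kappa^2\int(\cR_\kappa+\omega_\kappa^2)\,d\pi+C\cJ(\varrho)\int\delta^{-2q}d\pi .
\end{align*}
Inserting this in (\ref{almost}) proves (\ref{weakeq}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Write $\varrho=\varrho_\gamma$ and $\varrho_s=(1-s)\varrho_0+s\varrho$, with $0<s<1$. Lemma \ref{weak} for $\varrho_s$, followed by Lemma \ref{elem} i), gives
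\begin{equation}\label{step}
\Tr(D^2\gamma)\geq K_m\int\tr\varrho^{1+2/m}-\cE(\varrho,\varrho_s)-C_1\cE(\varrho_s,\varrho_0)-C\cJ(\varrho_0),
\end{equation}
where we may take $C_1\geq1$. Let $H=\cE(\varrho,\varrho_0)-\cE(\varrho,\varrho_s)$. The function $\cE(\varrho,\cdot)$ is convex, because $t^{2/m}$ is operator concave. Hence $H\geq s\,\cE(\varrho,\varrho_0)$. On the other hand, the definition of $\cE$ gives
$$H=\cE(\varrho_s,\varrho_0)+\frac{1-s}s\big(\cE(\varrho_s,\varrho_0)+\cE(\varrho_0,\varrho_s)\big)\geq\frac1s\,\cE(\varrho_s,\varrho_0).$$
For $s=1/(2C_1)$ we thus have
$$\cE(\varrho,\varrho_s)+C_1\cE(\varrho_s,\varrho_0)\leq\cE(\varrho,\varrho_0)-H/2\leq(1-s/2)\,\cE(\varrho,\varrho_0).$$
By (\ref{step}), the proposition holds with $\theta=s/2$.
\end{proof}

\section{The scalar case}

In this section we prove Theorem \ref{kinetic}. As $m$ has been fixed, all constants are now absolute unless a subscript indicates otherwise.

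We begin with the gain. For $F=0$ the next lemma is contained in \cite{LW}. We adapt the monotonicity argument of Stubbe \cite{St}, which rests on the sum rule of \cite{HS}.

\begin{lemma}\label{gain}
Let $s=1+m/2$. There is $\theta_1>0$ such that, for every dimension $d$, every bounded continuous $V\geq0$ and every $F\in C_c^\infty(\R^d;\R^d)$,
$$\tr\big(-\Delta+\theta_1(|F|^2+\operatorname{div}F)-V\big)_-^s\leq L_{s,d}\int_{\R^d}V^{s+d/2}.$$
\end{lemma}

\begin{proof}
By the min-max principle, we may work in a large ball with Dirichlet conditions. Let $U=|F|^2+\operatorname{div}F$ and $H_\alpha=\alpha(-\Delta+\theta_1U)-V$. Let $E_j$ be the eigenvalues of $H_\alpha$ and $\varphi_j$ real orthonormal eigenfunctions. Put $p_{jk}=\int\varphi_k\nabla\varphi_j$, $g(E)=sE_-^{s-1}$ and $g_j=g(E_j)$.

From $[H_\alpha,x]=-2\alpha\nabla$ we get $p_{jk}=0$ if $E_j=E_k$, and $\sum_k4\alpha|p_{jk}|^2/(E_k-E_j)=d$. Also $\int|\nabla\varphi_j|^2=\sum_k|p_{jk}|^2$. Consequently
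$$\alpha^{-d/2}\frac{\partial}{\partial\alpha}\big(\alpha^{d/2}\tr(H_\alpha)_-^s\big)=-\sum_{j,k}|p_{jk}|^2\Big(\frac{g_j+g_k}2-\bar g_{jk}\Big)-\theta_1\sum_jg_j\int U\varphi_j^2,$$
where $\bar g_{jk}$ is the mean of $g$ between $E_j$ and $E_k$. With $F_{jk}=\int F\varphi_j\varphi_k$,
\begin{align*}
-\sum_jg_j\int U\varphi_j^2&=\sum_{j,k}\Big((g_j-g_k)F_{jk}\cdot p_{jk}-\frac{g_j+g_k}2|F_{jk}|^2\Big)\\
&\leq\frac12\sum_{j,k}|p_{jk}|^2\frac{(g_j-g_k)^2}{g_j+g_k},
\end{align*}
the terms with $g_j=g_k=0$ being omitted.

For some $\theta_1>0$ depending only on $s$,
$$\frac{g_j+g_k}2-\bar g_{jk}\geq\frac{\theta_1}2\,\frac{(g_j-g_k)^2}{g_j+g_k}.$$
Indeed, by homogeneity we may take $E_j=-1<E_k$. Since $s>2$, the quotient of the two expressions is continuous and positive, with positive limits as $E_k\to-1$ and as $E_k\to\infty$. Thus $\alpha^{d/2}\tr(H_\alpha)_-^s$ is nonincreasing. Its limit as $\alpha\to0$ is given by Weyl's law, and the lemma follows.
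\end{proof}

From now on $N\geq2m$ and $n=N/2-1$. By approximation and lower semicontinuity, we may assume in Theorem \ref{kinetic} that $u_j\in C_c^\infty(\R^N)$. Put
$$\mathcal I=\int_{\R^N}|\nabla\sqrt\rho|^2 .$$
The natural coefficient to associate with $\rho$ is $(\rho/c_N)^{2/N}$. We need a regularized version of it.

\begin{lemma}\label{reg}
Let $0<\epsilon<1$. There is a smooth function $V>0$ on $\R^N$, with $V=O(|z|^{-2})$ at infinity, such that $\sigma=c_NV^{N/2}$ is integrable and, with $w=Nc_NV^n$,
\begin{enumerate}
\item[i)] $\Delta w\leq(\epsilon N)^{-1}Vw$, and $\nabla\log w$ is bounded;
\item[ii)] $\int(\rho+\sigma)|\nabla\log w|^2\leq16\,\mathcal I$;
\item[iii)] $\int\big(K_N\rho^{1+2/N}-V\rho+L_NV^{1+N/2}\big)\leq2\epsilon\,\mathcal I$.
\end{enumerate}
\end{lemma}

\begin{proof}
We regard $w$ as the unknown, so that $\sigma$ is a constant multiple of $w^{1+1/n}$, and we solve
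\begin{equation}\label{pde}
-\epsilon\Delta w+\sigma=\rho .
\end{equation}
Minimizing the corresponding convex functional on $\dot H^1(\R^N)$ gives a solution $w\geq0$. It lies below the Newtonian potential of $\rho/\epsilon$, so $w=O(|z|^{2-N})$. It is positive by the strong maximum principle, and hence smooth. Near infinity $\Delta w=O(|z|^{-2})\,w$. Harnack's inequality and interior estimates then give $\nabla^j\log w=O(|z|^{-j})$ for $j=1,2$. This justifies the integrations by parts below. It also shows, by the divergence theorem, that $\sigma\in L^1$. Part i) follows from (\ref{pde}), since $\sigma=Vw/N$.

Let $f=\partial_i\log w$. Differentiating (\ref{pde}), we find
$$\epsilon(w\Delta f+2\nabla w\cdot\nabla f)=(\rho+\sigma/n)f-\partial_i\rho .$$
We multiply by $f$, integrate by parts and use (\ref{pde}) again:
$$\epsilon\int w|\nabla f|^2+\int\Big(\frac{\rho+\sigma}2+\frac\sigma n\Big)f^2=\int f\,\partial_i\rho .$$
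Summing over $i$ and applying the Cauchy--Schwarz inequality gives ii).

Next we multiply (\ref{pde}) by $(\rho-\sigma)/w$ and integrate by parts:
$$\int\frac{(\rho-\sigma)^2}w=\epsilon\int\Big(\nabla\rho\cdot\nabla\log w-\big(\rho+\frac\sigma n\big)|\nabla\log w|^2\Big)\leq\epsilon\,\mathcal I .$$
The inequality $t^{2/N}\leq1+\frac2N(t-1)$, for $t=\rho/\sigma$, shows that the integrand in iii) is at most $2(\rho-\sigma)^2/w$. This proves iii).
\end{proof}

Fix a real $\tau\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\tau(t-j)^2=1$, and set
$$\tau_j=\tau(\sqrt N\log V-j),\qquad\Omega_j=\{|\sqrt N\log V-j|<1\}.$$
Each $\Omega_j$ is bounded, and each point lies in at most two of them. Since $\nabla\log w=n\nabla\log V$,
\begin{equation}\label{ims}
P:=\sum_j|\nabla\tau_j|^2\leq\frac CN\,|\nabla\log w|^2 .
\end{equation}

Let $S$ be an $m$-dimensional subspace of $\R^N$. We write $z=(x,y)\in S\times S^\perp$ and take $\hh=L^2(S^\perp)$. On $\hh$ we define
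$$A(x)=-\Delta_y-V+\sum_j|\nabla_y\tau_j|^2,\qquad\varrho_0=c_mA_-^{m/2}.$$
Since $L_mL_{1+m/2,N-m}=L_N$, Lemma \ref{gain} with $F=0$ gives
\begin{equation}\label{lw}
L_m\int\tr A_-^{1+m/2}\,dx\leq L_N\int V^{1+N/2}.
\end{equation}
In particular $\varrho_0\in\cP$. Because $-A_-\leq A$, every $\varrho\in\cP$ satisfies
\begin{equation}\label{EA}
\cE(\varrho,\varrho_0)\leq\int\tr\big(K_m\varrho^{1+2/m}+A\varrho+L_mA_-^{1+m/2}\big)\,dx .
\end{equation}
We denote by $\mathbb E_S$ the mean over uniformly distributed $S$.

\begin{lemma}\label{cost}
$\mathbb E_S\,\cJ(\varrho_0)\leq C_\epsilon N^{-1/2}\,\mathcal I$.
\end{lemma}

\begin{proof}
We compare $\varrho_0$ with a density built from nearly constant coefficients. Let
$$E_j=e^{j/\sqrt N},\qquad t_j=n/E_j,\qquad V_j=\max\{E_{j-1},\min\{V,E_{j+1}\}\}.$$
Let $A_j(x)=-\Delta_y-V_j$, with Dirichlet conditions on a ball $|y|<R_j$, where $\Omega_j\subset\{|z|<R_j\}$. Define
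$$\varrho^{(j)}=c_m(A_j)_-^{m/2},\qquad\tilde\varrho=\sum_j\tau_j\varrho^{(j)}\tau_j .$$

\emph{Pointwise bounds.} Let $Y_s$ be a centred Gaussian vector in $S^\perp$ with variance $2t_js(1-s)$ in each coordinate, and put
$$\rho_j(z)=(4\pi t_j)^{-N/2}\int_0^1\mathbb E\,e^{t_jV_j(z+Y_s)}\,ds .$$
The Feynman--Kac formula and Jensen's inequality give the standard bound $e^{-t_jA_j}(y,y)\leq(4\pi t_j)^{m/2}\rho_j(z)$ (see \cite{Si}). Therefore
\begin{equation}\label{kernel}
(A_j)_-^{m/2}(y,y)\leq C\rho_j(z),\qquad(A_j)_-^{m/2-2}(y,y)\leq Ct_j^2\rho_j(z).
\end{equation}
We claim that, for $z\in\Omega_j$ and any fixed vector $\xi$ with projection $\xi_S$ on $S$,
\begin{equation}\label{point}
\mathbb E_S\,\rho_j(z)\leq C_\epsilon\sqrt N\,\sigma(z),\qquad
\mathbb E_S\big(|\xi_S|^2\rho_j(z)\big)\leq\frac{C_\epsilon}{\sqrt N}\,|\xi|^2\sigma(z).
\end{equation}

Since $|\log(V_j/E_j)|\leq N^{-1/2}$, we have $e^{t_jV_j}\leq Ce^n(V_j/E_j)^n$. Moreover $V_j^n\leq u+V(z)^n$, where $u=\min\{V,E_{j+1}\}^n$. By Lemma \ref{reg} i) and Kato's inequality, $\Delta u\leq u/(\epsilon t_j)$ in the sense of distributions. The function $Y\mapsto\exp(Y\cdot e/\sqrt{\epsilon t_j})$, with $|e|=1$, solves the corresponding equation. So the mean of $u(z+Y)$ over any sphere $|Y|=R$ is at most $u(z)$ times the mean of this exponential.

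When $S$ is random, the law of $Y_s$ is invariant under rotations. Hence
$$\mathbb E_S\mathbb E\,u(z+Y_s)\leq u(z)\,\mathbb E_S\mathbb E\exp(Y_s\cdot e/\sqrt{\epsilon t_j})\leq e^{1/(4\epsilon)}V(z)^n .$$
By Stirling's formula, we conclude that
$$\mathbb E_S\,\rho_j(z)\leq C_\epsilon\,\Gamma(n+2)\,e^nn^{-n-1}\,\sigma(z)\leq C_\epsilon\sqrt N\,\sigma(z).$$
Given $Y_s$, the subspace $S$ is uniformly distributed in $Y_s^\perp$. So the conditional mean of $|\xi_S|^2$ is at most $m|\xi|^2/(N-1)$. This gives the second inequality in (\ref{point}).

\emph{The oscillation of $\tilde\varrho$.} The function $f(E)=E_-^{m/4}$ satisfies
$$|f(E)-f(E')|^2\leq(E-E')^2\big(f'(E)^2+f'(E')^2\big).$$
Expanding in the eigenfunctions of $A_j(x)$ and $A_j(x')$ and using (\ref{kernel}), we get
\begin{multline*}
\|f(A_j(x))-f(A_j(x'))\|_2^2\\
\leq Ct_j^2\int|V_j(x,y)-V_j(x',y)|^2\big(\rho_j(x,y)+\rho_j(x',y)\big)\,dy .
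\end{multline*}
The function $V_j$ is Lipschitz, and $t_j|\nabla_xV_j|\leq C|\nabla_x\log w|\,\one_{\Omega_j}$ almost everywhere. Letting $x'\to x$, we obtain
$$\big\|\nabla_x(\varrho^{(j)})^{1/2}\big\|_2^2\leq C\int\one_{\Omega_j}|\nabla_x\log w|^2\rho_j\,dy .$$
Now $\tilde\varrho=GG^*$, where $G$ is the row with entries $\tau_j(\varrho^{(j)})^{1/2}$. By (\ref{point}) and Lemma \ref{reg}, $G\in H^1$ for almost every $S$, and then $\tilde\varrho\in\cP$ by Sobolev's inequality. Lemma \ref{elem} ii) gives
\begin{equation}\label{Jt}
\cJ(\tilde\varrho)\leq C\sum_j\int_{\Omega_j}\big(P+|\nabla_x\log w|^2\big)\rho_j .
\end{equation}

\emph{The distance from $\tilde\varrho$ to $\varrho_0$.} By the IMS localization formula, $A=\sum_j\tau_jA_j\tau_j$. Jensen's inequality, applied on the eigenfunctions of $A$ and of $\tilde\varrho$, gives
$$\tr A_-^{1+m/2}\leq\sum_j\tr\tau_j^2(A_j)_-^{1+m/2},\qquad\tr\tilde\varrho^{\,1+2/m}\leq\sum_j\tr\tau_j^2(\varrho^{(j)})^{1+2/m}.$$
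If $A_j\varphi=E\varphi$, then $\langle\tau_j\varphi,A_j\tau_j\varphi\rangle=\int(E\tau_j^2+|\nabla_y\tau_j|^2)|\varphi|^2$. As $V_j=V$ on $\Omega_j$, it follows that
$$\tr(A\tilde\varrho)\leq\sum_j\tr(\tau_j^2A_j\varrho^{(j)})+C\sum_j\int\one_{\Omega_j}P\rho_j\,dy .$$
We insert these three bounds in (\ref{EA}). The terms containing $\tau_j^2$ cancel, by the case of equality in (\ref{young}). Hence
\begin{equation}\label{Et}
\cE(\tilde\varrho,\varrho_0)\leq C\sum_j\int_{\Omega_j}P\rho_j .
\end{equation}

By Lemma \ref{elem} i), $\cJ(\varrho_0)$ is at most a constant times the sum of the right sides of (\ref{Jt}) and (\ref{Et}). We average over $S$ and use (\ref{ims}) and (\ref{point}):
$$\mathbb E_S\,\cJ(\varrho_0)\leq\frac{C_\epsilon}{\sqrt N}\int\sigma|\nabla\log w|^2 .$$
Lemma \ref{reg} ii) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kinetic}]
Let $\gamma$ be the projection onto the span of the $u_j$. For each $S$ it is a state on $L^2(S;\hh)$. Put
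\begin{gather*}
T=\sum_j\int|\nabla u_j|^2,\qquad T_0=K_N\int\rho^{1+2/N},\\
T_S=\sum_j\int|\nabla_yu_j|^2+K_m\int\tr\varrho_\gamma^{1+2/m}\,dx .
\end{gather*}

Fix $x$, and let $H$ be the operator of Lemma \ref{gain} on $S^\perp$, with coefficient $(\rho(x,\cdot)/c_N)^{2/N}$. By (\ref{young}) and Klein's argument,
$$\tr\big(K_m\varrho_\gamma^{1+2/m}+H\varrho_\gamma\big)\geq-L_m\tr H_-^{1+m/2}.$$
We apply Lemma \ref{gain} and optimize over $F$, using
$$\sup_F\int(F\cdot\nabla_y\rho-|F|^2\rho)\,dy=\int|\nabla_y\sqrt\rho|^2dy .$$
After integration in $x$, this gives
\begin{equation}\label{final1}
T_S-T_0\geq\theta_1\int|\nabla_y\sqrt\rho|^2 .
\end{equation}

On the other hand, (\ref{EA}), (\ref{lw}), (\ref{ims}) and Lemma \ref{reg} give
$$\cE(\varrho_\gamma,\varrho_0)\leq T_S-\int(V-P)\rho+L_N\int V^{1+N/2}\leq T_S-T_0+\Big(2\epsilon+\frac CN\Big)\mathcal I .$$
Proposition \ref{key} says that $T\geq T_S-(1-\theta)\cE(\varrho_\gamma,\varrho_0)-C\cJ(\varrho_0)$. Therefore
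$$T-T_0\geq\theta\,(T_S-T_0)-\Big(2\epsilon+\frac CN\Big)\mathcal I-C\cJ(\varrho_0).$$
We average over $S$. By (\ref{final1}) and Lemma \ref{cost},
$$T-T_0\geq\Big(\theta\theta_1\Big(1-\frac mN\Big)-2\epsilon-\frac{C_\epsilon}{\sqrt N}\Big)\mathcal I .$$
Choose $\epsilon=\theta\theta_1/8$. For all large $N$ the bracket is at least $c=\theta\theta_1/2$, and the theorem is proved.
\end{proof}

\end{document}
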